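\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\def\a{\alpha}
\def\b{\beta}
\def\ep{\epsilon}
\def\ka{\kappa}
\def\de{\delta}
\def\si{\sigma}
\def\om{\omega}
\def\Om{\Omega}
\def\La{\Lambda}
\def\pa{\partial}
\def\pb{\bar\partial}
\def\les{\lesssim}
\def\uu{\langle u\rangle}
\def\cF{\mathcal F}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title{Global solutions of quasilinear wave equations on backgrounds with several receding black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove small data global existence for quasilinear wave systems with null condition on backgrounds containing \textbf{any finite number of bodies that move apart} with distinct velocities. The bodies may be large, carry $1/r$ tails, trap light and have horizons. The problem is reduced to two linear estimates for each body taken separately. We verify these for Schwarzschild black holes under $O(1/t)$ perturbations and, when the equation is semilinear near the hole, for all subextremal Kerr black holes. Near the bodies the solution decays like $t^{-2+\de}$. The main step uses the Doppler effect to show that the energy of order $N$ grows at most like $t^{C\log N}$.
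\end{abstract}

\section{Introduction}

We consider the Cauchy problem
\begin{equation}
\label{EQ}
\begin{cases}
\Box_g\phi+H^{\mu\nu}(t,x,\phi,\pa\phi)\pa_{\mu\nu}\phi=F(t,x,\phi,\pa\phi),\\
\phi(t_0,x)=\ep\phi_0(x),\quad \pa_t\phi(t_0,x)=\ep\phi_1(x)
\end{cases}
\end{equation}
in $3+1$ dimensions. The unknown is vector valued, the coefficients $H^{\mu\nu}=H^{\nu\mu}$ are scalar, and the data are smooth with compact support. The metric $g$ describes finitely many bodies, for instance black holes, which move away from one another. We ask whether the null condition still guarantees global existence for small $\ep$.

\bigskip

In Minkowski space quadratic terms can produce blow up from arbitrarily small data \cite{John81}. Christodoulou \cite{Chr} and Klainerman \cite{Kl} proved that the null condition prevents this. Their theorem has been extended to the exterior of an obstacle \cite{MS} and of one black hole \cite{Luk, LT, DHRT1, DHRT2, Hintz}. Yang \cite{Yang} used the method of Dafermos and Rodnianski \cite{DRnew} to treat media that never become stationary. He assumed that the inhomogeneity stays in a fixed cylinder, and reduced global existence to two integrated local energy estimates. Quasilinear equations were treated in \cite{Yang2}.

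\bigskip

In all these works the inhomogeneity is at rest in some frame, so that one can commute with a time translation tangent to it and with the rotations about it. Neither is available for two bodies in relative motion. Yet this is the expected late time picture in general relativity, where an isolated system should resolve into finitely many Kerr black holes that move apart. Data leading to several black holes are constructed in \cite{SW}. Linear waves with several moving \emph{potentials} were studied by Chen \cite{Chen} and by Chen and Jendrej \cite{CJ}. A moving \emph{metric} is different, since every scattering changes the frequency of a wave by a fixed factor. For periodically moving obstacles this can cause exponential growth \cite{PR}. We know of no earlier global existence theorem for null form equations on an asymptotically flat background with more than one black hole.

\bigskip

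We now describe the backgrounds. Let $m$ be the Minkowski metric, $r=|x|$, $\om=x/r$, $u=t-r$ and $\pa=(\pa_t,\nabla)$. Fix distinct velocities $v_1,\dots,v_J$ with $|v_j|<1$, and put
\[
y_j=x-v_jt,\qquad \rho_j=\langle y_j\rangle,\qquad \rho=\min_j\rho_j,\qquad X_j=\pa_t+v_j\cdot\nabla .
\]
The $j$-th \emph{body} consists of a set $K_j\subset\mathbb R^3$, either empty or an open solid ellipsoid, and a smooth Lorentzian metric $g_j$ on $\{y_j\notin K_j\}$. The components of $g_j$ depend only on $y_j$ and satisfy $|\pa^\a(g_j-m)|\les\rho_j^{-1-|\a|}$. The background is a smooth Lorentzian metric $g$ on
\[
\mathcal M=\{t\geq t_0,\ y_j\notin K_j\text{ for all }j\},
\]
where $t_0\geq1$ is so large that the removed sets have disjoint closures. For $g_j$ and for $g$ we require that the slices $t=const$ be spacelike, and that $\{y_j\in\pa K_j\}$ be a spacelike future boundary. Thus no boundary condition is needed. For a black hole this boundary lies just inside the horizon.

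Let $U_j(\lambda)=\{|y_j|\leq\lambda t\}$. Fix $c>0$ such that the cones $U_j(2c)$ are disjoint and lie in $\{r\leq(1-3c)t\}$. We call $\{r\leq(1-c)t\}$ the \emph{interior} and $\{r\geq(1-2c)t\}$ the \emph{exterior}. Write
\[
|f|_k=\sum_{|\a|\leq k}|V^\a f|.
\]
In the interior $V$ ranges over $tX_j$ and $\rho_j\pa_i$, where $j$ is the nearest body. In the exterior $V$ ranges over
\[
\Gamma=\{\pa_\mu,\ x_i\pa_l-x_l\pa_i,\ t\pa_i+x_i\pa_t,\ S=t\pa_t+r\pa_r\}.
\]
The definitions are equivalent where they overlap.

The functions $F$ and $H$ are smooth, and all their derivatives in $V$ and in $(\phi,\pa\phi)$ are bounded when $|\phi|+|\pa\phi|\leq1$. Suppressing component indices, we assume
\[
F=A^{\mu\nu}\pa_\mu\phi\pa_\nu\phi+O(|\phi|^3+|\pa\phi|^3),\qquad
H^{\mu\nu}=A^{\mu\nu\lambda}\pa_\lambda\phi+O(|\phi|^2+|\pa\phi|^2).
\]
The \emph{null condition} is that, in the exterior and for all $k$ and $\eta>0$,
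\begin{equation}
\label{null}
|A^{\mu\nu}\pa_\mu u\pa_\nu u|_k+|A^{\mu\nu\lambda}\pa_\mu u\pa_\nu u\pa_\lambda u|_k\les t^{-1+\eta}\uu .
\end{equation}
This includes the classical null condition for constant coefficients. It also includes wave maps on the backgrounds below.

For the linear estimates we regard $H^{\mu\nu}$ as given functions of $(t,x)$, and we set $\Box_H=\Box_g+H^{\mu\nu}\pa_{\mu\nu}$ and
\[
G_\a[\psi]=\pa^\a\Box_g\psi+H^{\mu\nu}\pa_{\mu\nu}\pa^\a\psi,
\]
\[
E_n[\psi](t)=\sum_{|\a|\leq n}\|\pa\pa^\a\psi(t)\|_{L^2},\qquad D_n[\psi](t)=\sum_{|\a|\leq n}\|G_\a[\psi](t)\|_{L^2}.
\]
Let $h^{\mu\nu}=g^{\mu\nu}-m^{\mu\nu}$. Our assumptions are the following.
\begin{itemize}
\item[$\mathcal A1$]: \textsl{For all $k$ and $\eta>0$,}
\begin{align*}
|g^{\mu\nu}-g_j^{\mu\nu}|_k&\les t^{-1+\eta}&&\text{in }U_j(c),\\
|h^{\mu\nu}|_k&\les(t+r)^{-1+\eta}&&\text{outside }\textstyle\bigcup_jU_j(c),\\
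|h^{\mu\nu}\pa_\mu u\pa_\nu u|_k&\les(t+r)^{-2+\eta}\uu&&\text{in the exterior.}
\end{align*}
\item[$\mathcal A2$]: \textsl{There are $\La_0\geq1$ and $\ell\in\mathbb N$ such that the following holds for every $j$ and $n$. If $\psi$ is supported in $U_j(c)$ and $|H|+|\pa H|\leq\ep'/t$, with $\ep'$ small and $s$ large depending on $n$, then}
\begin{equation}
\label{onebodyE}
E_n[\psi](t)\leq C_n(t/s)^{\La_0}E_n[\psi](s)+C_n\int_s^t(t/t')^{\La_0}D_n[\psi](t')dt',\qquad t\geq s.
\end{equation}
\textsl{If $\psi$ is defined on $\{y_j\notin K_j\}$ and vanishes in the far past, and $\Box_{g_j}\psi$ is supported in $\{\rho_j\leq R\}$, then in spacetime norms}
\begin{equation}
\label{onebodyI}
\|\pa^{\leq n}\psi\|_{L^2(\rho_j\leq R)}\leq C_{n,R}\|\pa^{\leq n+\ell}\Box_{g_j}\psi\|_{L^2}.
\end{equation}
\textsl{If the coefficient $H$ in \eqref{EQ} vanishes on $U_j(c)$, then \eqref{onebodyE} is required only for $H=0$.}
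\end{itemize}
Each inequality in $\mathcal A2$ involves only one body. The first permits polynomial growth, and the second permits a loss of derivatives.

\begin{thm}
\label{main}
Assume the null condition \eqref{null} and $\mathcal A1$, $\mathcal A2$, and let $\de>0$. For any smooth compactly supported $\phi_0$, $\phi_1$ there is $\ep_0>0$ such that \eqref{EQ} has a unique global smooth solution on $\mathcal M$ whenever $0<\ep<\ep_0$. The solution satisfies
\begin{itemize}
\item[(1)] Energy bound: $\quad\|\pa\phi(t)\|_{L^2}\leq C\ep$.
\item[(2)] Pointwise decay: $\quad|\phi|+|\pa\phi|\leq C\ep\,t^{-1}\langle t-r\rangle^{-1+\de}$.
\end{itemize}
The constants depend on the data only through their support and finitely many derivatives.
\end{thm}

The coordinates in which a Kerr black hole is a body are given in Section \ref{secproof}.

\begin{thm}
\label{examples}
Assume $\mathcal A1$. Then $\mathcal A2$ holds if each body is of one of the following types.
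\begin{itemize}
\item[(1)] $g_j$ is Schwarzschild with mass $M_j$, and $|g-g_j|\les 1/t$ where the area radius is at most $3M_j$.
\item[(2)] $g_j$ is Kerr with $|a_j|<M_j$, and on $U_j(c)$ we have $g=g_j$ and $H=0$.
\item[(3)] $K_j$ is empty, $X_j$ is timelike for $g_j$, and \eqref{onebodyI} holds.
\end{itemize}
\end{thm}

\begin{cor}
\label{corBH}
Take any number of Schwarzschild black holes, with arbitrary masses and distinct velocities, and let $g=m+\sum_j(g_j-m)$ for large $t$. After a logarithmic correction of $r$ near the light cone, Theorem \ref{main} applies to $g$. The same is true for subextremal Kerr black holes, provided that $H$ and the tails of the other holes are cut off in an arbitrarily narrow cone around each rotating hole.
\end{cor}

\begin{remark}
The bodies and their relative velocities need not be small. Condition $\mathcal A1$ allows outgoing radiation in the metric. It also allows the trajectories to drift by $z_j\log t$, as they do under Newtonian attraction. Such a drift is removed by the change of variables $x\mapsto x-\chi(y_j/t)z_j\log t$, where $\chi$ is a cutoff.
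\end{remark}

\begin{remark}
The backgrounds are prescribed, and we do not claim that they solve the Einstein equations. We do not prove \eqref{onebodyE} for perturbations of a rotating black hole. This one-body estimate, which is close in spirit to \cite{DHRT2, MaS, Hintz}, is all that is needed to remove the restrictions in case (2). Although $g$ has no stationary limit, each body has one, so our theorem does not contain that of \cite{Yang}.
\end{remark}

Away from the bodies, the effect of the curved metric on a wave is small at late times, but only after a loss of many derivatives. Interpolation recovers this loss if the energy of order $N$ grows like $t^{\La_N}$ with $\La_N\ll N$. A direct argument gives only $\La_N\sim N$. The reason is that a wave may be scattered about $\log t$ times, and each change of rest frame costs a factor $C^N$. However, since the bodies recede, a wave passing from one to another is shifted to the red. We express this through the vector field $S$ and a weight built from the retarded proper times of the bodies, and obtain $\La_N=O(\log N)$.

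\bigskip

Several tools are borrowed. One-body estimates were used as a black box in \cite{MS, Yang, DHRT1}. The ghost weight is due to Alinhac \cite{Al}. Commuting with $S$, and then alternating between the flat fundamental solution and a local energy estimate, comes from Metcalfe, Tataru and Tohaneanu \cite{MTT}. For one body, the norms $|\cdot|_k$ measure the b-regularity used by Hintz \cite{Hintz}.

\bigskip

Section 2 collects preliminaries and extends \eqref{onebodyI} to the whole space. Section 3 contains the Doppler estimate. Section 4 shows that a slightly weakened form of the pointwise decay improves itself, and Section 5 derives that weakened form from the bootstrap assumptions. The theorems are proved in Section 6.

\section{Integrated Local Energy Inequality}

We work for $t\geq T/2$, where $T$ is a large time to be chosen. Implicit constants never depend on $T$, on the final time $T_*$, or on the size of the solution. The exponent $\eta>0$ may be taken as small as we wish. The hypotheses persist when $c$ is decreased, and we shall decrease it depending only on the velocities.

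The causal future of a compact set lies in $\{r\leq t+R_0\}$ for some $R_0$. Indeed, let $R(t)>0$ solve $R'=t^{-5/4}(1+R)$, so that $R$ is bounded. On the hypersurface $u+R(t)=0$, condition $\mathcal A1$ gives
\[
g^{-1}(du+R'dt,du+R'dt)\leq Ct^{-3/2}(1+R)-R'<0
\]
after a time that does not depend on the size of $R$. Causal curves therefore cannot leave $\{u+R\geq0\}$. From now on all functions on $\mathcal M$ are supported in $\{r\leq t+R_0\}$. There $\rho\les t$, and Hardy's inequality gives $\|t^{-1}\psi(t)\|_{L^2}\les\|\pa\psi(t)\|_{L^2}$.

\bigskip

We cover this region, with bounded overlap, by \emph{boxes} on which $t\sim\tau$ and on which $\rho$ and $\uu$ are comparable to constants. In the interior we use the coordinates $(t/\tau,y_j/\si)$ with $\si\sim\rho$. In the exterior we use $(t/\tau,u/\si,\om)$ with $\si\sim\uu$. In these coordinates the boxes are uniformly Lipschitz domains of unit size, and $|f|_k$ is equivalent to the size of the coordinate derivatives of order at most $k$. The time intervals of the boxes can be made to end at any prescribed final time. Thus the Sobolev, Gagliardo--Nirenberg and Moser inequalities hold uniformly on boxes. In particular
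\begin{equation}
\label{moser}
\|V^\a f\,V^{\a'}f'\|_{L^2}\les\|f\|_{L^\infty}\||f'|_a\|_{L^2}+\|f'\|_{L^\infty}\||f|_a\|_{L^2},\qquad|\a|+|\a'|\leq a.
\end{equation}

Write $\pa_\mu=\pa_\mu u\,\pa_t+\pb_\mu$, so that $\pb_0=0$ and $\pb_i=\pa_i+\om_i\pa_t$. We have $|f|_{k+1}\les t|\pa f|_k+|f|$ everywhere, and $|\pa f|_k\les\rho^{-1}|f|_{k+1}$ in the interior. In the exterior
\begin{equation}
\label{good}
|\pa f|_k\les\uu^{-1}|f|_{k+1},\qquad|\pb f|_k\les t^{-1}|f|_{k+1}.
\end{equation}
Let $\Box$ be the flat wave operator, and put
\[
\cP=\Box_g-\Box=h^{\mu\nu}\pa_{\mu\nu}+h^\nu\pa_\nu,\qquad \cF=F-H^{\mu\nu}\pa_{\mu\nu}\phi .
\]

\begin{lem}
\label{structure}
In the interior, $|h^{\mu\nu}|_k+\rho|h^\nu|_k\les\rho^{-1}+t^{-1+\eta}$. In the exterior,
\[
|h^\nu|_k\les t^{-1+\eta}\uu^{-1},\qquad|h^\nu\pa_\nu u|_k\les t^{-2+\eta},
\]
and the same bounds hold for $\pa_\mu h^{\mu\nu}$. If $|\phi|_{k+2}\les1$, then
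\begin{align*}
|\cP\phi|_k&\les\rho^{-3}t^\eta|\phi|_{k+2},&|\cF|_k&\les\rho^{-2}|\phi|_{k+2}^2+|\phi|_{k+2}^3&&\text{in the interior},\\
|\cP\phi|_k&\les t^{-2+\eta}\uu^{-1}|\phi|_{k+2},&|\cF|_k&\les t^{-1+\eta}\uu^{-1}|\phi|_{k+2}^2+|\phi|_{k+2}^3&&\text{in the exterior}.
\end{align*}
\end{lem}
\begin{proof}
We have $h^\nu=\pa_\mu h^{\mu\nu}+g^{\mu\nu}\pa_\mu\log\sqrt{-\det g}$. The interior bounds follow from $\mathcal A1$. In the exterior,
\[
\pa_\mu h^{\mu\nu}\pa_\nu u=\pa_t(h^{\mu\nu}\pa_\mu u\pa_\nu u)+\pb_\mu h^{\mu\nu}\pa_\nu u,\qquad m^{\mu\nu}\pa_\nu u\,\pa_\mu=-\om^i\pb_i ,
\]
and \eqref{good} gives the bounds for $h^\nu$. For $\cP\phi$ and the quadratic part of $\cF$, replace each $\pa_\mu$ by $\pa_\mu u\,\pa_t+\pb_\mu$. Every resulting term either contains $\pb$, or has its coefficient contracted with $\pa u$ in all indices. Now use \eqref{good}, \eqref{null} and $\mathcal A1$.
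\end{proof}

The fields in $\Gamma$ commute with $\Box$, except that $\Box S=(S+2)\Box$. Hence
\begin{equation}
\label{commute}
\Box_g\Gamma^\a\psi=\tilde\Gamma^\a\Box_g\psi+\sum_{|\a'|<|\a|}\cP_{\a'}\Gamma^{\a'}\psi,
\end{equation}
where $\tilde\Gamma^\a$ is obtained by replacing $S$ with $S+2$, and $\cP_{\a'}$ has order two and no term of order zero. In the exterior, the coefficients of $\cP_{\a'}$ and their derivatives are $O(\rho^{-1}t^\eta)$. When $\Gamma^\a=S^a$, only powers of $S$ occur and this bound holds everywhere, because $S=tX_j+y_j\cdot\nabla$.

\begin{prop}
\label{ILE}
Let $d=\ell+2$. Suppose that $\psi$ is defined on $\{y_j\notin K_j\}$, vanishes in the far past and has compact support on each slice. Then for all $n$ and $\tau$,
\[
\|\rho_j^{-\frac12-\eta}\pa^{\leq n}\pa\psi\|_{L^2(t\leq\tau)}+\|\rho_j^{-\frac32-\eta}\psi\|_{L^2(t\leq\tau)}\les\|\rho_j^{\frac12+\eta}\pa^{\leq n+d-1}\Box_{g_j}\psi\|_{L^2(t\leq\tau)}.
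\]
\end{prop}
\begin{proof}
Extend $f=\Box_{g_j}\psi$ past $t=\tau$ by a higher order reflection at fixed $y_j$, and cut it off at $t=\tau+1$. By causality it then suffices to treat $\tau=\infty$.

Let $\tilde g$ be a stationary interpolation between $m$ on $\{|y_j|\leq R/2\}$ and $g_j$ on $\{|y_j|\geq R\}$. Then $|\pa^\a(\tilde g-m)|\les R^{-1/2}\rho_j^{-|\a|-1/2}$. For large $R$, the local energy estimate for small perturbations of Minkowski space \cite{MT} (see also \cite{MST}) applies in the rest frame of the body. It states that forward solutions satisfy
\[
\|\rho_j^{-\frac12-\eta}\pa\psi\|_{L^2}+\|\rho_j^{-\frac32-\eta}\psi\|_{L^2}\les\|\rho_j^{\frac12+\eta}\Box_{\tilde g}\psi\|_{L^2}.
\]
Commutation with $X_j$ and elliptic estimates extend this to all orders without loss.

Let $\chi(y_j)$ vanish for $|y_j|\leq R$ and equal $1$ for $|y_j|\geq2R$. Let $\psi_1$ be the forward solution of $\Box_{\tilde g}\psi_1=\chi f$. Then $\psi_2=\psi-\chi\psi_1$ satisfies
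\[
\Box_{g_j}\psi_2=(1-\chi^2)f-[\Box_{g_j},\chi]\psi_1 .
\]
The right hand side is supported in $\{|y_j|\leq2R\}$, so \eqref{onebodyI} bounds $\pa^{\leq n+1}\psi_2$ there. Finally, $\Box_{\tilde g}(\chi\psi_2)$ is supported in the same set and has now been bounded. The estimate for $\tilde g$ therefore controls $\chi\psi_2$.
\end{proof}

\section{Weighted Energy Inequality}

In this section $H$ is smooth and $|H|+|\pa H|\leq\ep'/t$. We first define the weight. Let $(t_j',y_j')$ be the Lorentz frame with the same origin in which the line $x=v_jt$ is at rest, and let $\hat X_j=\pa_{t_j'}$. This is a constant multiple of $X_j$. Put
\[
w_j=t_j'-|y_j'|,\qquad w=\max\{w_1,\dots,w_J,\theta t\}.
\]
On the line $x=v_jt$ we have $w_j=\sqrt{t^2-r^2}$. For $i\neq j$ the velocities are distinct, so on this line $y_i'\neq0$ and
\[
w_i<(t_i'^2-|y_i'|^2)^{1/2}=w_j .
\]
Hence, for small $\theta$ and $c$,
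\begin{equation}
\label{weight}
w=w_j\ \text{ on }U_j(c),\qquad w\sim t,\qquad|\nabla w|\leq\pa_tw\les1 .
\end{equation}
Since $S=t_j'\pa_{t_j'}+y_j'\cdot\pa_{y_j'}$, every Minkowski null covector $\xi$ satisfies
\begin{equation}
\label{doppler}
|\xi(\hat X_j)|\leq w^{-1}|\xi(S)|\leq\big(1+C|y_j|/t\big)|\xi(\hat X_j)|\qquad\text{on }U_j(c).
\end{equation}
It is essential that the constant in the first inequality is exactly $1$.

\begin{lem}
\label{far}
Suppose that $\psi$ vanishes on $\bigcup_jU_j(\nu)$, where $0<\nu\leq c$. If $T$ is large and $\ep'$ is small, depending on $\nu$ and $n$, then \eqref{onebodyE} holds for $\psi$. Moreover, for $s\leq t\leq2s$,
\begin{equation}
\label{wE}
\|w^{-n}\pa\psi(t)\|_{L^2}\leq C\|w^{-n}\pa\psi(s)\|_{L^2}+C\int_s^t\|w^{-n}\Box_H\psi\|_{L^2}dt',
\end{equation}
with $C$ independent of $n$ and $\nu$.
\end{lem}
\begin{proof}
Put $\tilde g^{\mu\nu}=g^{\mu\nu}+H^{\mu\nu}$ and
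\[
J^\mu=\tilde g^{\mu\nu}\pa_\nu\psi\,\pa_t\psi-\tfrac12\de^\mu_0\tilde g^{\lambda\nu}\pa_\lambda\psi\pa_\nu\psi .
\]
For large $T$ we have $\frac14|\pa\psi|^2\leq-J^0\leq|\pa\psi|^2$. If $\tilde g$ were $m$, we would have $J^\mu\pa_\mu u=-\frac12|\pb\psi|^2$ and, by \eqref{weight}, $J^\mu\pa_\mu w\leq0$. Let
\[
e[\psi]=(t^{-2+\eta}+\ep't^{-1})|\pa\psi|+t^{-1+\eta}\uu^{-1}|\pb\psi|.
\]
Splitting derivatives as in Lemma \ref{structure}, we find
\[
|\pa_\mu J^\mu-\Box_H\psi\,\pa_t\psi|+\uu^{-\frac32}\big|J^\mu\pa_\mu u+\tfrac12|\pb\psi|^2\big|+t^{-1}(J^\mu\pa_\mu w)_+\les e[\psi]|\pa\psi|.
\]
Take $\varpi=w^{-2n}e^{q(u)}$, where $q$ is bounded and $q'=-\uu^{-3/2}$. Integration of $\pa_\mu(\varpi J^\mu)$ over a slice gives
\[
\frac d{dt}\int\varpi(-J^0)dx+\frac12\int\varpi\uu^{-\frac32}|\pb\psi|^2dx\leq\int\varpi\big(|\Box_H\psi|+C_{n,\nu}e[\psi]\big)|\pa\psi|dx .
\]
We absorb the term of $e[\psi]$ containing $\pb\psi$ into the left hand side. The remaining coefficient of $|\pa\psi|^2$ is $C_{n,\nu}(t^{-2+2\eta}+\ep'/t)$, which is a small multiple of $1/t$. Gronwall's inequality gives \eqref{wE}.

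For \eqref{onebodyE}, apply the same inequality with $\varpi=e^{q(u)}$ to each $\pa^\a\psi$, $|\a|\leq n$, and sum. The errors are of the type just absorbed, because Lemma \ref{structure} and the same splitting give
\[
|\Box_H\pa^\a\psi-G_\a[\psi]|=|[\cP,\pa^\a]\psi|\les\sum_{|\b|\leq n}e[\pa^\b\psi].\qedhere
\]
\end{proof}

The following is the main estimate of the paper.

\begin{prop}
\label{key}
There is a constant $C_*$, depending only on the background, with the following property. Let $N\geq2$ and $\La_N=C_*\log N$. If $T$ is large and $\ep'$ is small, depending on $N$, then every $\psi$ which vanishes for $t\leq T$ satisfies
\[
\sup_{t\leq T_*}t^{-p}E_b[\psi](t)\les\sup_{t\leq T_*}t^{-p}\int_T^tD_b[\psi](s)ds,\qquad 0\leq b\leq N,\quad p\geq\La_N .
\]
\end{prop}

Fix $b$ and $\psi$, and put
\[
Q(t)=\sup_{s\leq t}E_b[\psi](s),\qquad I(t)=\int_T^tD_b[\psi](s)ds .
\]
We write $\cR(t)$ for any quantity bounded by $\vartheta Q(t)+C_{N,\vartheta}I(t)$, where $\vartheta$ can be made arbitrarily small by taking $T$ large and $\ep'$ small. The next lemma converts \eqref{doppler} into an $L^2$ inequality with the same constant.

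\begin{lem}
\label{freeze}
Let $\Om\subset\Om'$ be cones, defined by requiring $x/t$ to lie in a compact set and in a bounded open neighborhood of it, respectively. Assume that the closure of this neighborhood contains no $v_j$. Let $\Theta_1(\xi)$ and $\Theta_2(\xi)$ be homogeneous polynomials of degree $n$, $1\leq n\leq b$, whose coefficients are uniformly continuous functions of $x/t$. If $|\Theta_1|\leq K|\Theta_2|$ on $\Om'$ for all null $\xi$, then at each time $t$,
\[
\|\Theta_1(\pa)\pa\psi\|_{L^2(\Om)}\leq K\|\Theta_2(\pa)\pa\psi\|_{L^2(\Om')}+\cR(t).
\]
\end{lem}
\begin{proof}
For $|\a|\leq b-1$, the function $\pa_tG_\a$ is one of the $G_{\a'}$ with $|\a'|\leq b$, plus $\pa_tH^{\mu\nu}\pa_{\mu\nu}\pa^\a\psi$. The Sobolev inequality on $[t-1,t]$ therefore gives $\|\pa^\a\Box_g\psi(t)\|_{L^2(\Om')}\leq\cR(t)$.

Take cutoffs $\chi_i(x)$ of bounded overlap, adapted to balls of radius $\zeta t$ in $\Om'$, such that $\sum\chi_i^2\leq1$ with equality on $\Om$. Let $\psi_i$ solve the flat wave equation with data $\chi_i\cdot(\psi,\pa_t\psi)$ at time $t$. We eliminate higher time derivatives by means of $\pa_t^2\psi=\Delta\psi+\cP\psi-\Box_g\psi$. The coefficients of $\cP$ and the derivatives of $\chi_i$ tend to zero as $t\to\infty$. Using Hardy's inequality for the undifferentiated term, we obtain for fixed $\zeta$
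\[
\Big(\sum_i\|\chi_i\pa^\a\psi-\pa^\a\psi_i\|_{L^2}^2\Big)^{1/2}\leq\cR(t),\qquad|\a|=n+1 .
\]
Let $\Theta_{1,i}$ and $\Theta_{2,i}$ be the polynomials frozen at the center of the $i$-th ball. The energy of a flat wave is the sum of the energies of its two half waves. Plancherel's theorem thus gives
\[
\|\Theta_{1,i}(\pa)\pa\psi_i\|_{L^2}\leq K\|\Theta_{2,i}(\pa)\pa\psi_i\|_{L^2}.
\]
Square and sum over $i$. The error made by freezing the coefficients is at most $\vartheta Q(t)$ if $\zeta$ is small.
\end{proof}

We shall apply the lemma to $w^{-n}\pa S^n\psi$. This equals $\Theta(\pa)\pa\psi$ with $\Theta=(\xi(S)/w)^n$, up to an error $O(t^{-1}|\pa^{\leq n-1}\pa\psi|)$.

\begin{proof}[Proof of Proposition \ref{key}]
In this proof a plain $C$ is independent of $N$. Let $\nu=c/(24N)$ and $c'=c/100$. Define $P_0=\|\pa\psi\|_{L^2}$ and, for $1\leq n\leq b$,
\[
P_n(t)=\sum_j\|\pa\hat X_j^n\psi\|_{L^2(U_j(3\nu))}+\|w^{-n}\pa S^n\psi\|_{L^2(\mathcal M\setminus\bigcup_jU_j(2\nu))}.
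\]
Let $P=\sum_{n\leq b}P_n$. We claim that
\begin{equation}
\label{step}
P(t)\leq CN\,P(s)+\cR(t),\qquad s=t/(1+c').
\end{equation}

Take a partition of unity consisting of cutoffs $\chi_j(x/t)$, equal to $1$ on $U_j(c/2)$ and supported in $U_j(c)$, together with $1-\sum\chi_j$. Each member $\chi$ satisfies
\begin{equation}
\label{cut}
D_n[\chi\psi]\les D_n[\psi]+t^{-1}\|\pa^{\leq n}\pa\psi\|_{L^2(\operatorname{supp}\pa\chi)}+t^{-1}P_0 .
\end{equation}
Take $n=0$ and apply \eqref{onebodyE} or Lemma \ref{far} to each piece. Gronwall's inequality gives $P_0(t)\leq CP_0(s)+CI(t)$. Now let $n\geq1$.

\emph{Near the bodies.} Put $\Psi=\hat X_j^n\psi$. Since $X_j$ is Killing for $g_j$, condition $\mathcal A1$ gives
\[
\|\Box_H\Psi\|_{L^2(U_j(c))}\les D_b[\psi]+t^{-2+\eta}E_b[\psi].
\]
Let $\chi(x)$ equal $1$ for $|x-v_js|\leq cs/4$ and vanish for $|x-v_js|\geq cs/2$. Solve $\Box_H\tilde\Psi=\chi\Box_H\Psi$ with data $\chi\cdot(\Psi,\pa_t\Psi)$ at time $s$. Away from the bodies the propagation speed is less than $2$. So up to time $t$, the function $\tilde\Psi$ is supported in $U_j(c)$ and equals $\Psi$ on $U_j(c/8)$. We apply \eqref{onebodyE} to it \emph{at order zero} and obtain
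\[
\sup_{[s,t]}\|\pa\Psi\|_{L^2(U_j(c/8))}\leq C\|\pa\Psi(s)\|_{L^2(U_j(c/2))}+\cR(t).
\]
On $U_j(c/2)\setminus U_j(3\nu)$ we use Lemma \ref{freeze} and the first inequality in \eqref{doppler}, for which $K=1$. Since $3\nu\leq c/8$, we conclude that
\begin{equation}
\label{near}
\sup_{[s,t]}\|\pa\hat X_j^n\psi\|_{L^2(U_j(3\nu))}\leq CP_n(s)+\cR(t).
\end{equation}

\emph{Away from the bodies.} Let $\Om$ be the union of the sets $\{\nu\leq|y_j|/t\leq2\nu\}$. We use Lemma \ref{freeze} and the second inequality in \eqref{doppler}, now with $K=(1+C\nu)^n\leq C$. Together with \eqref{near} this gives
\begin{equation}
\label{annulus}
\sup_{[s,t]}\|w^{-n}\pa S^n\psi\|_{L^2(\Om)}\leq CP_n(s)+\cR(t).
\end{equation}
Let $\chi(x/t)$ vanish on $\bigcup U_j(\nu)$ and equal $1$ outside $\bigcup U_j(2\nu)$, with $|\pa\chi|\leq C/(\nu t)$. For $a\leq n-1$ we have $w^{-n}|\pa^{\leq1}\pa S^a\psi|\les t^{-1}|\pa^{\leq n}\pa\psi|$. Hence \eqref{commute} yields
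\[
\|w^{-n}\Box_H(\chi S^n\psi)\|_{L^2}\leq\frac C{\nu t}\|w^{-n}\pa S^n\psi\|_{L^2(\Om)}+C_N\big(D_b[\psi]+t^{-2+\eta}E_b[\psi]\big).
\]
Apply \eqref{wE} to $\chi S^n\psi$, and use \eqref{annulus} both for the source and for the part of the data in $\Om$. The second term of $P_n(t)$ is then at most $C\nu^{-1}P_n(s)+\cR(t)$. This proves \eqref{step}.

\emph{The full energy.} On a neighborhood of the supports of the $\pa\chi_j$, the vector field $S/w$ is uniformly timelike. By Lemma \ref{freeze}, the norm of $\pa^{\leq b}\pa\psi$ on these supports is $\les P+\cR$. We now apply \eqref{onebodyE} and Lemma \ref{far} at order $b$, \emph{once}, on the whole interval $[T,t]$. By \eqref{cut},
\begin{equation}
\label{full}
E_b[\psi](t)\les\int_T^t(t/s)^{\La_0}\Big(D_b[\psi](s)+\frac{P(s)+\cR(s)}s\Big)ds .
\end{equation}
Choose $C_*$ such that $\La_N\geq\La_0+1$ and $(1+c')^{\La_N}\geq2CN$, with $C$ from \eqref{step}. Let $P^*$, $Q^*$ and $I^*$ be the suprema over $t\leq T_*$ of $t^{-p}P$, $t^{-p}Q$ and $t^{-p}I$. Then \eqref{step} and \eqref{full} give
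\[
P^*\leq\tfrac12P^*+\vartheta Q^*+C_{N,\vartheta}I^*,\qquad Q^*\leq C_N(P^*+\vartheta Q^*)+C_{N,\vartheta}I^* .
\]
Taking $\vartheta$ small finishes the proof.
\end{proof}

We now combine the two propositions. For functions vanishing for $t\leq T$ define
\[
\nn f_p=\sup_{\tau\leq T_*}\tau^{-p-\frac12}\|f\|_{L^2(t\leq\tau)} .
\]
A dyadic decomposition in time shows that $\nn{t^qf}_{p+q}\sim\nn f_p$ when $p\geq0$ and $p+q\geq0$.

\begin{cor}
\label{linear}
In the setting of Proposition \ref{key}, write $\Box_g\psi=f_1+f_2$, where both terms vanish for $t\leq T$. Then
\begin{align}
\label{linE}
\nn{\pa^{\leq b}\pa\psi}_p&\les\sum_{|\b|\leq b}\nn{t(\pa^\b f_1+H^{\mu\nu}\pa_{\mu\nu}\pa^\b\psi)}_p+\nn{(t\rho)^{\frac12}\pa^{\leq b+d}f_2}_{p-3\eta},\\
\label{linL}
\nn{(t/\rho)^{\frac12}\pa^{\leq b}\pa\psi}_{p+3\eta}&\les\nn{\pa^{\leq b+d}\pa\psi}_p+\nn{(t\rho)^{\frac12}\pa^{\leq b+d}\Box_g\psi}_p .
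\end{align}
\end{cor}
\begin{proof}
When $f_2=0$, \eqref{linE} follows from Proposition \ref{key} and the Cauchy--Schwarz inequality on dyadic time intervals.

In general, let $\chi_j$ and $\tilde\chi_j$ be cutoffs in $x/t$ supported in $U_j(c)$, with $\chi_j=1$ on $U_j(c/2)$ and $\tilde\chi_j=1$ on the support of $\chi_j$. Let $\psi_j$ be the forward solution of $\Box_{g_j}\psi_j=\chi_jf_2$. Apply the first case to $\psi-\sum\tilde\chi_j\psi_j$. Apart from derivatives of $(1-\sum\chi_j)f_2$, which is supported where $\rho\sim t$, the new source terms are supported in the cones $U_j(c)$. There they are bounded by
\[
t^{-1+\eta}\big(|\pa^{\leq b+1}\pa\psi_j|+t^{-1}|\psi_j|\big).
\]
Proposition \ref{ILE} controls these terms, as well as $\tilde\chi_j\psi_j$ itself.

For \eqref{linL}, apply Proposition \ref{ILE} to $\chi_j\psi$. The coefficients of $\Box_g-\Box_{g_j}$ and of $[\Box_g,\chi_j]$ are $O(t^{-1+\eta})$, and the zero order term of the commutator is $O(t^{-2})$ and is handled by Hardy's inequality. Outside the cones $U_j(c/2)$ we have $\rho\sim t$, and there is nothing to prove.
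\end{proof}

\section{Pointwise Decay of the Solution}

We first move the data to time $T$. For fixed $T$ and small $\ep$, local theory gives a solution of \eqref{EQ} up to time $T+2$, which is $O_T(\ep)$ in any fixed Sobolev norm. Multiply the solution by a cutoff in $t$ which vanishes for $t\leq T$ and equals $1$ for $t\geq T+1$. The product, still called $\phi$, vanishes for $t\leq T$ and solves
\begin{equation}
\label{EQf}
\Box_g\phi=\cF+f ,
\end{equation}
with $f$ supported in $\{T\leq t\leq T+1\}$. Only finitely many weighted norms of $f$ occur below. We put $\ep_1=C_T\ep$, where $C_T$ is so large that each of these norms, with an extra factor $t^{10}$, is at most $\ep_1$.

We may assume that $\de\leq\frac14$. Set
\[
W=t^{-1}\uu^{-1+\de},\qquad\ka=\de/100,\qquad k_0=2d+4 .
\]

\begin{prop}
\label{decay}
Suppose that $\ep_1\leq1$ and that $|\phi|_{k_0}\les\ep_1t^\ka W$ for $t\leq T_*$. Then, for $t\leq T_*$,
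\[
|\phi|\les T^{-\ka}\ep_1W,\qquad|\pa\phi|_1\les T^{-\ka}\ep_1t^{-1}.
\]
In the exterior, the second bound holds with an additional factor $\uu^{-1}$.
\end{prop}
\begin{proof}
Take $\eta=\ka$ in Lemma \ref{structure}. We obtain
\begin{align}
\label{srcext}
|\cF+f|_d+|\cP\phi|_d&\les\ep_1t^{-3+3\ka}\uu^{-2+\de}&&\text{in the exterior},\\
\label{srcint}
|\cF+f|_d\les\ep_1\rho^{-2}t^{-1}W,\quad|\cP\phi|_d&\les\ep_1\rho^{-3}t^{2\ka}W&&\text{in the interior}.
\end{align}

\emph{Step 1: the flat fundamental solution.} Let $\chi_0$ be a function of the $y_j$ which vanishes near the sets $K_j$ and equals $1$ for $\rho\geq R$. Then $\chi_0\phi$ is defined on all of Minkowski space, and
\[
|\Box(\chi_0\phi)|\les\ep_1T^{-\ka}t^{-3+4\ka}\uu^{-2+\de}+\ep_1\sum_j\rho_j^{-3}t^{-2+\de+2\ka}1_{U_j(c)} .
\]
The source is supported in $\{t\geq T,\ r\leq t+R_0\}$. Since the fundamental solution is positive, we may treat the terms separately.

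The first term is radial. As in \cite{John79}, we write the radial solution formula in null coordinates and integrate first in $u$. This term contributes at most a multiple of
\[
\ep_1T^{-\ka}\,\frac1r\int_{|t-r|}^{t+r}\langle s\rangle^{-2+4\ka}ds\les\ep_1T^{-\ka}t^{-1}\uu^{-1+4\ka}.
\]

For the $j$-th term of the sum we use the rest frame of the body. If $c$ is small, then $|y_j'|\leq t_j'/2$ on $U_j(c)$. Consider a source point $(s,z)$ in this frame on the backward cone of $(t_j',y_j')$. It satisfies $|s-w_j|\leq|z|\leq s/2$, so $T\les s\sim w_j$. Moreover $w_j\sim u$, because $w_j(t_j'+|y_j'|)=t^2-r^2$. The contribution is therefore at most a multiple of
\[
\ep_1w_j^{-2+\de+2\ka}\int_{|z|\leq w_j}\frac{dz}{\langle z\rangle^3|y_j'-z|}\les\ep_1\rho_j^{-1}\uu^{-2+\de+3\ka},
\]
and it vanishes unless $u\gtrsim T$.

These two bounds give $|\phi|\les T^{-\ka}\ep_1W$ in the exterior. In the interior they give
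\[
|\phi|\les\ep_1t^{-\de/2}W\qquad\text{for }\rho\gtrsim t^{1/2}.
\]
Interpolating with the hypothesis on each box, we also get
\begin{equation}
\label{mid}
|\phi|_{d+2}\les\ep_1t^{-\de/5}W\qquad\text{for }\rho\sim t^{1/2}.
\end{equation}

\emph{Step 2: the region $\rho_j\les t^{1/2}$.} Fix $\tau\leq T_*$ and let $W_\tau=\tau^{-2+\de}$. Put $\psi=\chi(y_j/\tau^{1/2})\chi_1(t/\tau)\phi$. Here $\chi$ is a cutoff equal to $1$ on a large ball, and $\chi_1$ vanishes for $t\leq\tau/4$ and equals $1$ for $t\geq\tau/2$. By \eqref{srcint}, \eqref{mid} and $\mathcal A1$, for $t\leq\tau$ we have
\[
|\pa^{\leq d}\Box_{g_j}\psi|\les\ep_1W_\tau\big(\tau^{-1-\de/5}1_{\rho_j\sim\tau^{1/2}}+\tau^{-1+2\ka}\rho_j^{-1}1_{\rho_j\les\tau^{1/2}}\big).
\]
The first term comes from the spatial cutoff. The second accounts for the time cutoff, for $\cF+f$ and for $g-g_j$. Proposition \ref{ILE} with $n=0$ and $\eta=\ka$ now gives
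\[
\|\rho_j^{-\frac32-\ka}\psi\|_{L^2(t\leq\tau)}\les\ep_1W_\tau\,\tau^{\frac12+\frac\ka2-\frac\de5}.
\]
Thus on each box with $\tau/2\leq t\leq\tau$ and $\rho_j\les\tau^{1/2}$, the root mean square of $\phi$ is $\les\ep_1W_\tau\tau^{-\de/6}$. On a unit domain in four dimensions, $\|\phi\|_{L^\infty}^2\les\|\phi\|_{L^2}\|\phi\|_{C^2}$. Hence
\[
|\phi|\les\ep_1W_\tau\tau^{-\de/12+\ka/2}\leq T^{-\ka}\ep_1W_\tau .
\]
This completes the estimate of $\phi$.

\emph{Step 3: derivatives.} In the interior the hypothesis already gives $|\pa\phi|_1\les\ep_1t^{-2+\de+\ka}$. In the exterior let $\psi$ be $\phi$ or $\Gamma\phi$. By \eqref{srcext},
\[
|(\pa_t+\pa_r)(\pa_t-\pa_r)(r\psi)|=|r^{-1}\Delta_\om\psi-r\Box\psi|\les\ep_1t^{-2+3\ka}\uu^{-1+\de}.
\]
Integrate along an outgoing null ray. The ray starts either at $t=T$, where $\psi$ vanishes, or on $r=(1-2c)t$. In the latter case $t\sim\uu$ at the starting point, and the initial value is $O(\ep_1t^{-2+\de+\ka})$. We find
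\[
|(\pa_t-\pa_r)(r\psi)|\les\ep_1\uu^{-1+\de}\max\{T,\uu\}^{-1+3\ka}\les T^{-\ka}\ep_1\uu^{-1}.
\]
By \eqref{good}, the derivatives $\pb\psi$ and the term $\psi/r$ are $O(\ep_1t^{-1+\ka}W)$, which is also acceptable.
\end{proof}

\section{Bootstrap Argument}

We now show that the conclusions of Proposition \ref{decay} imply its hypothesis. The parameters are chosen as follows. Given $N$, let $n$ be the least integer such that $(\La_N+5)k_0\leq\ka(n-3)$. Put
\[
b_a=(n-a)(2d+2)+d+1\quad(0\leq a\leq n),\qquad\eta=\frac1{10(n+1)(b_0+2)} .
\]
Since $n$, $b_0$ and $\La_N$ are $O(\log N)$, we can fix $N$ so large that
\begin{equation}
\label{choice}
(\La_N+3)(b_0+2)\leq\eta(N-4).
\end{equation}
This is where the slow growth of $\La_N$ is used.

\begin{prop}
\label{boot}
Let $T$ be large and $\ep_1$ small. Suppose that, for $t\leq T_*$,
\begin{equation}
\label{BA}
|\phi|\leq\ep_1W,\qquad|\pa\phi|_1\leq\ep_1t^{-1}.
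\end{equation}
Then $|\phi|_{k_0}\les\ep_1t^\ka W$ for $t\leq T_*$.
\end{prop}

By \eqref{BA}, the function $H=H(t,x,\phi,\pa\phi)$ satisfies $|H|+|\pa H|\les\ep_1/t$, so Section 3 applies. We first estimate ordinary derivatives of very high order. We then exchange some of them for the vector fields $V$.

\subsection{Ordinary derivatives}

For $|\a|\leq N$ we have $G_\a[\phi]=\pa^\a(F+f)-[\pa^\a,H^{\mu\nu}]\pa_{\mu\nu}\phi$. By \eqref{BA}, the quantities $\phi$, $\pa\phi$ and $\pa^2\phi$ are $O(\ep_1/t)$. Moser's product and commutator inequalities on spacetime domains of unit size therefore give
\[
\nn{tG_\a[\phi]}_{\La_N}\les\ep_1\nn{\pa^{\leq N}\pa\phi}_{\La_N}+\ep_1\nn{t^{-1}\phi}_{\La_N}+\ep_1 .
\]
By \eqref{linE} and Hardy's inequality,
\begin{equation}
\label{top}
\nn{\pa^{\leq N}\pa\phi}_{\La_N}+\nn{t^{-1}\phi}_{\La_N}\les\ep_1 .
\end{equation}
Sobolev embedding then yields $|\pa^{\leq N-4}\pa\phi|_1\les\ep_1t^{\La_N+2}$. Interpolating with \eqref{BA} on unit domains and using \eqref{choice}, we obtain
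\begin{equation}
\label{low}
|\pa^{\leq b_0+2}\pa\phi|_1\les\ep_1t^{-1+\eta}.
\end{equation}

\subsection{Two estimates on a box}

Put $Y_{a,b}=|\pa^{\leq b}\pa\phi|_a$. For $a\geq1$ we collect the lower order quantities in
\[
Y'_{a,b}=Y_{a,b-1}+Y_{a-1,b+1}+t^{-1}|\phi| ,
\]
where $Y_{a,-1}=0$. Note that $t^{-1}|\phi|_a\les Y'_{a,b}$. Let $\chi_e(r/t)$ vanish for $r\leq(1-2c)t$ and equal $1$ for $r\geq(1-c)t$. In this subsection $\|\cdot\|$ is the $L^2$ norm on a box.

\begin{lem}
\label{nonlin}
For $a\leq n$ and $b\leq b_0$,
\begin{equation}
\label{nl1}
\|t|\pa^{\leq b}\cF|_a\|\les\|t^{2\eta}(Y_{a,b+1}+t^{-1}|\phi|)\| .
\end{equation}
If $a\geq1$, $|\b|\leq b$, and $Z$ is $S^a$ or $\chi_e\Gamma^\a$ with $|\a|=a$, then
\begin{equation}
\label{nl2}
\|t(\pa^\b Z\cF+H^{\mu\nu}\pa_{\mu\nu}\pa^\b Z\phi)\|\les\ep_1\|Y_{a,b}\|+\|t^{2\eta}Y'_{a,b}\| .
\end{equation}
\end{lem}
\begin{proof}
Distribute the ordinary derivatives first, and then apply \eqref{moser} and its analogue for composite functions. The factors placed in $L^\infty$ are bounded by \eqref{BA} and \eqref{low}. This proves \eqref{nl1}. It also gives, for $a\geq1$,
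\[
|\pa^{\leq b}H|_1\les\ep_1t^{-1+\eta},\qquad\||\pa^{\leq b}H|_a\|\les\|Y_{a,b}\|+\|t^\eta Y'_{a,b}\| .
\]

Consider next the contribution of $F$ to \eqref{nl2}. A quadratic term produces the products $\|\pa^{\b_1}\pa\phi\|_{L^\infty}\|Y_{a,|\b_2|}\|$ with $|\b_1|+|\b_2|\leq b$. If $\b_1=0$ we use \eqref{BA}. Otherwise $|\b_2|\leq b-1$ and we use \eqref{low}. A term of higher degree is bounded by $\ep_1^2\|t^{-2+2\eta}(Y_{a,b}+|\phi|_a)\|$. After multiplication by $t$, all these are acceptable.

In the quasilinear term, the part in which all derivatives fall on $\pa^2\phi$ cancels. Commuting $Z$ with $\pa$ leaves an error $O(|H|(Y_{a,b}+Y'_{a,b}))$. The other terms are bounded multiples of
\[
(V^{\a_1}\pa^{\b_1}H)(V^{\a_2}\pa^{\b_2}\pa^2\phi),\qquad|\a_1|+|\a_2|\leq a,\quad|\b_1|+|\b_2|\leq b,
\]
with $(|\a_2|,|\b_2|)\neq(a,b)$.

Suppose that $\a_1=0$. The second factor is then bounded by $Y_{a,b}+Y'_{a,b}$. It is bounded by $Y'_{a,b}$ alone unless $|\b_1|\leq1$, and in that case the first factor is $O(\ep_1/t)$.

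Suppose that $\a_1\neq0$. We apply \eqref{moser}, with $a-1$ in place of $a$, to $V\pa^{\b_1}H$ and $\pa^{\b_2}\pa^2\phi$. This gives the bound
\[
\||\pa^{\b_1}H|_1\|_{L^\infty}\|Y_{a-1,b+1}\|+\|\pa^{\b_2}\pa^2\phi\|_{L^\infty}\||\pa^{\b_1}H|_a\| .
\]
In the last product we use \eqref{BA} if $\b_2=0$. Otherwise we use \eqref{low} and $|\b_1|\leq b-1$.
\end{proof}

\begin{lem}
\label{elliptic}
Let $R$ be a large constant and $a\geq1$. On an interior box with $\rho\geq R$,
\[
\||\pa\psi|_a\|\les\|\pa S^a\psi\|+\||\pa\psi|_{a-1}\|+\|\rho|\Box_g\psi|_{a-1}\| ,
\]
where the norms on the right are taken on a slightly wider box with the same time interval.
\end{lem}
\begin{proof}
On the box, where $\rho\sim\si$, the fields $V$ are equivalent to $S$ and $\si\nabla$. Substituting $\pa_t=t^{-1}(S-x\cdot\nabla)$, we get
\[
\Box_g\psi=\Big(\de^{il}-\frac{x^ix^l}{t^2}+O(R^{-1}+t^{-1/2})\Big)\pa_{il}\psi+O(t^{-1})S\pa\psi+O(\si^{-1})\pa\psi .
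\]
The coefficients obey the same bounds after applying the fields $V$, and the leading operator is uniformly elliptic in the interior. Apply interior elliptic regularity at fixed time to $S^{a-i}\psi$, $1\leq i\leq a$, after subtracting its mean. The $\pa_t$ derivative is recovered from the substitution above. In this way $(\si\nabla)^i\pa S^{a-i}\psi$ is bounded by $(\si\nabla)^{i-1}\pa S^{a-i+1}\psi$ and the last two terms in the statement. Here we use that $\si[\Box_g,S^{a-i}]\psi$ and its first $i-1$ derivatives $\si\nabla$ are $O(|\pa\psi|_{a-1})$. The lemma follows by induction on $i$.
\end{proof}

\subsection{Proof of Proposition \ref{boot}}

Say that a quantity is \emph{controlled with exponent $p$} if its norm $\nn\cdot_p$ is $\les\ep_1$. For $a=0,1,\dots,n$ in turn, we shall control
\[
Y_{a,0},\ Y_{a,1},\ \dots,\ Y_{a,b_a},\qquad\text{and then}\qquad L_a=(t/\rho)^{\frac12}|\pa^{\leq b_a-d-1}\pa S^a\phi| .
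\]
The exponent starts at $\La_N$ and increases by at most $10\eta$ at each step. By the choice of $\eta$, it never exceeds $\La_N+1$. The quantities $Y_{0,b}$ and $t^{-1}\phi$ are controlled by \eqref{top}.

By \eqref{commute}, we have $\Box_gS^a\phi=f_1+f_2$, where
\[
f_1=(S+2)^a(\cF+f),\qquad f_2=\sum_{i<a}\cP_iS^i\phi .
\]
The coefficients of $\cP_i$ are $O(\rho^{-1}t^\eta)$, and $b_a+d+1=b_{a-1}-d-1$. Therefore
\begin{equation}
\label{f2}
(t\rho)^{\frac12}|\pa^{\leq b_a+d}f_2|\les t^\eta\sum_{i<a}L_i .
\end{equation}
Once $Y_{a,b_a}$ is controlled, \eqref{linL}, \eqref{nl1} and \eqref{f2} control $L_a$.

It remains to treat $Y_{a,b}$ with $a\geq1$. Suppose that all earlier quantities are controlled with exponent $p-10\eta$. These include $Y'_{a,b}$. Put
\[
\mathcal Y=\ep_1+\ep_1\nn{Y_{a,b}}_p ,
\]
which is finite because $\phi$ is smooth on a compact set. By \eqref{linE}, Lemma \ref{nonlin} and \eqref{f2},
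\begin{equation}
\label{Sa}
\nn{\pa^{\leq b}\pa S^a\phi}_p\les\mathcal Y .
\end{equation}

\emph{The interior.} Where $\rho\les R$ we have $tX_j=S-y_j\cdot\nabla$ with $y_j$ bounded. Hence
\[
Y_{a,b}\les\sum_{i\leq a}|\pa^{\leq b+a-i}\pa S^i\phi| .
\]
The term $i=a$ is bounded by \eqref{Sa}. The others are already controlled, since $b+a-i\leq b_i$.

Where $\rho\geq R$ we apply Lemma \ref{elliptic} to $\pa^\b\phi$, $|\b|\leq b$. By Lemma \ref{structure},
\[
\rho|\Box_g\pa^\b\phi|_{a-1}\les t|\pa^{\leq b}(\cF+f)|_{a-1}+t^\eta Y_{a-1,b},
\]
and this is controlled by \eqref{nl1}. So the part of $\nn{Y_{a,b}}_p$ coming from the interior is $\les\mathcal Y$.

\emph{The exterior.} Apply \eqref{linE}, with $f_2=0$, to $\chi_e\Gamma^\a\phi$, where $|\a|=a$. The nonlinear terms are bounded by Lemma \ref{nonlin}. After applying $\pa^{\leq b}$, the commutators in \eqref{commute} are $O(t^{-1+\eta}Y_{a-1,b+1})$. The terms containing derivatives of $\chi_e$ are $O(t^{-1}(Y_{a,b}+Y'_{a,b}))$. They are supported in the interior, where we have just estimated $Y_{a,b}$. So the remaining part of $\nn{Y_{a,b}}_p$ is also $\les\mathcal Y$.

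For small $\ep_1$ we conclude that $\nn{Y_{a,b}}_p\les\ep_1$, which completes the induction.

In particular $\nn{|\phi|_n}_{\La_N+2}\les\ep_1$. Every box has volume $\gtrsim1$, so Sobolev embedding gives
\[
|\phi|_{n-3}\les\ep_1t^{\La_N+3}\les\ep_1t^{\La_N+5}W .
\]
Interpolating with \eqref{BA} on each box, we obtain
\[
|\phi|_{k_0}\les\ep_1W\,t^{(\La_N+5)k_0/(n-3)}\leq\ep_1t^\ka W .\qquad\qed
\]

\section{Proof of the Main Theorems}
\label{secproof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $N$ as in Section 5. If \eqref{BA} holds up to time $T_*$, then Propositions \ref{boot} and \ref{decay} show that it holds with an additional factor $CT^{-\ka}$, where $C$ is independent of $T$ and $T_*$. Choose $T$ so large that this factor is at most $\frac12$ and that Section 3 applies. Then choose $\ep_0$ so small that the solution exists up to time $T+2$ and that $\ep_1=C_T\ep$ is as small as required.

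The bounds \eqref{BA} are trivially true at $T_*=T$. By continuity they hold on the whole interval of existence. They keep $\pa^{\leq2}\phi$ small, so the standard continuation criterion \cite{Hor} shows that the solution is global and smooth.

We have also shown that $|\pa\phi|\les\ep_1t^{-1}\uu^{-1}$ in the exterior, and that $|\pa\phi|\les\ep_1t^{-2+\de+\ka}$ in the interior. Integrating the squares of these bounds gives (1). Running the argument with $\de/2$ in place of $\de$ gives (2).
\end{proof}

We now explain how a Kerr black hole is regarded as a body. Let $(t^*,r',\om)$ be the horizon penetrating Kerr-star coordinates of \cite{DRSR}, and put $y'=r'\om$. Restrict to $r'\geq r_0$, with $r_0$ slightly less than the horizon radius. Let $\gamma=(1-|v_j|^2)^{-1/2}$. Define $y_j$ by multiplying the component of $y'$ along $v_j$ by $\gamma^{-1}$, and set
\[
t=\gamma\big(t^*+\chi(r')\,v_j\cdot y'\big),\qquad x=y_j+v_jt .
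\]
Here $\chi=0$ for $r'\leq R_1$ with $R_1$ large, $\chi=1$ near infinity, and $r'|\chi'|$ is small. The slices $t=const$ are then spacelike, and $X_j=\gamma^{-1}\pa_{t^*}$. Near infinity the change of variables is a Lorentz boost, so $g_j$ has the required form.

\begin{proof}[Proof of Theorem \ref{examples}]
We use two known facts about Kerr with $|a|<M$, including $a=0$. The first is that the nondegenerate energy of every order of a solution of the homogeneous wave equation is uniformly bounded on the slices $t^*=const$. This is \cite[Theorems 3.1 and 3.2]{DRSR}, extended slightly past the horizon by the red-shift estimate \cite{DRlec}. The second is the inhomogeneous integrated local energy estimate at all orders, with a loss independent of the order. For this see \cite[Theorem D.1 and Section 3.6]{DHRT1}, restated in \cite[Theorem 3.1]{DHRT2}. For sources of compact spatial support it gives \eqref{onebodyI}. It remains to prove \eqref{onebodyE}.

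\emph{Case (2).} A slice $t=const$ agrees with a slice $t^*=const$ for $r'\leq R_1$, and the parts of the two slices in $r'\geq R_1$ have the same domain of dependence. There $X_j$ is a timelike Killing field. So for a homogeneous solution the $X_j$-energies of $X_j^i\psi$ through these two parts are equal. By elliptic estimates, the energies of order $n$ on the two slices are comparable. Thus $E_n$ is uniformly bounded for homogeneous solutions. Duhamel's formula gives \eqref{onebodyE}, with the higher time derivatives recovered from the equation.

\emph{Cases (1) and (3): a reduction.} Let $\tilde g$ be the metric with inverse $g^{\mu\nu}+H^{\mu\nu}$. Then $\Box_H=\Box_{\tilde g}+O(\ep'/t)\pa$, and the deformation tensor of $X_j$ for $\tilde g$ is $O(t^{-2+\eta}+\ep'/t)$. We claim that it suffices to prove \eqref{onebodyE} for $n=0$, with some exponent $\La$, together with
\begin{equation}
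\label{recover}
E_n[\psi](t)\les E_n[\psi](s)+\int_s^tD_n[\psi]dt'+\sup_{[s,t]}\Big(\sum_{i\leq n}\|\pa X_j^i\psi\|_{L^2}+\|\pa^{\leq n-1}\Box_g\psi\|_{L^2}\Big).
\end{equation}
Indeed, for $i\leq n$ and $|\a|\leq n-1$ we have
\[
\|\Box_HX_j^i\psi\|_{L^2}+\|X_jG_\a[\psi]\|_{L^2}\les D_n[\psi]+(t^{-2+\eta}+\ep'/t)E_n[\psi].
\]
Apply the estimate of order zero to $X_j^i\psi$, and integrate $G_\a$ along $X_j$. Insert the results in \eqref{recover}. For large $s$ and small $\ep'$, Gronwall's inequality gives \eqref{onebodyE} with $\La_0=\La+1$, for every $n$.

In case (3), the estimate of order zero is the energy identity for the multiplier $X_j$. Since $X_j$ is timelike, $\Box_g$ is an elliptic operator in $x$ modulo terms containing $X_j$. This gives \eqref{recover}.

\emph{Case (1).} Write $M=M_j$. In ingoing Eddington--Finkelstein coordinates $(v,r',\om)$, with $\Delta'=1-2M/r'$,
\[
\Box_{g_j}=2\pa_v\pa_{r'}+\Delta'\pa_{r'}^2+r'^{-2}\Delta_\om+\frac2{r'}\pa_v+\Big(\frac{2M}{r'^2}+\frac{2\Delta'}{r'}\Big)\pa_{r'} .
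\]
We use the red-shift vector field $\mathcal N$ of \cite[Section 3.3]{DRlec}. It is stationary, spherically symmetric, timelike and future directed, and it equals $X_j$ for large $r'$. On an interval $r_0\leq r'\leq r_1$ containing $2M$ in its interior, it has the form $q_1\pa_v-q_2\pa_{r'}$ with $q_2>0$, and the bulk term in its energy identity is $\gtrsim|\pa\psi|^2$. For large $t$ the last property persists for $\tilde g$.

Suppose first that $\psi$ is supported in $r'\leq r_1$. Let $\psi_{i\a l}=\pa_v^i\Om^\a\pa_{r'}^l\psi$, where $\Om$ denotes the rotations and $i+|\a|+l\leq n$. Order these functions first by total order and then by $l$. The formula for $\Box_{g_j}$ gives
\[
\Box_H\psi_{i\a l}=-\frac{2Ml}{r'^2}\pa_{r'}\psi_{i\a l}+O\Big(\sum_{\text{earlier}}|\pa\psi_{i'\a'l'}|+\sum_{|\b|\leq n}|G_\b[\psi]|+t^{-1+\eta}|\pa^{\leq n}\pa\psi|\Big).
\]
In the energy identity for $\mathcal N$, the first term paired with $-q_2\pa_{r'}\psi_{i\a l}$ has the favorable sign. It is also paired with $q_1\pa_v\psi_{i\a l}=q_1\pa_{r'}\psi_{i+1,\a,l-1}$, which is a derivative of an earlier function. The flux through $r'=r_0$ is favorable as well. Sum the identities with rapidly decreasing weights. We obtain an energy $\mathcal E\sim E_n[\psi]^2$ and a constant $c_n>0$ such that
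\[
\frac{d}{dt}\mathcal E+c_n\mathcal E\les D_n[\psi]\,\mathcal E^{1/2}.
\]
For general $\psi$, apply this after a cutoff which equals $1$ for $r'\leq r_2$, where $2M<r_2<r_1$. Using Hardy's inequality in $r'\geq r_2$, we get
\begin{equation}
\label{red}
E_n[\psi](t)\les E_n[\psi](s)+\int_s^tD_n[\psi]dt'+\sup_{[s,t]}\|\pa^{\leq n}\pa\psi\|_{L^2(r'\geq r_2)} .
\end{equation}
Since $X_j$ is timelike for $r'>2M$, elliptic estimates now give \eqref{recover}.

For the estimate of order zero we use that $|\tilde g-g_j|\les1/t$ for $r'\leq3M$. If $C_1$ is large, the hypersurface $r'=2M-C_1/t$ is spacelike for $\tilde g$ at late times. Near the horizon, $g_j(X_j,\mathcal N)$ is negative and bounded away from zero. So if $C_2$ is large, the field $X_j+C_2t^{-1}\mathcal N$ is timelike for $\tilde g$ in $r'\geq2M-C_1/t$. Its deformation tensor is $O(1/t)$. Its energy identity in this region gives
\[
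\|\pa\psi(t)\|_{L^2(r'\geq r_2)}^2\les E_0[\psi](s)^2+\int_s^t\big(t'^{-1}E_0[\psi]^2+D_0[\psi]E_0[\psi]\big)dt' .
\]
Combine this with \eqref{red} for $n=0$ and apply Gronwall's inequality. For $t\leq2s$ we obtain
\[
E_0[\psi](t)\leq CE_0[\psi](s)+C\int_s^tD_0[\psi]dt' .
\]
Iteration over dyadic intervals gives \eqref{onebodyE} for $n=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corBH}]
In $U_j(c)$, the tails of the other holes are $O(1/t)$ together with all their derivatives $t\pa$. The same is true after they are cut off by a function of $x/t$. So the first two conditions in $\mathcal A1$ hold, and each hole is of type (1) or (2) in Theorem \ref{examples}.

Near the light cone, $h^{\mu\nu}$ is a smooth homogeneous function of degree $-1$ plus a symbol of order $-2$. Hence, for a smooth function $\mu$ on the sphere,
\[
h^{\lambda\nu}\pa_\lambda u\pa_\nu u=\mu(\om)t^{-1}+O(t^{-2}\uu).
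\]
Replace $r$ by
\[
\tilde r=r-\tfrac12\chi(r/t)\mu(\om)\log t ,
\]
where $\chi$ is a cutoff equal to $1$ near $1$ and supported in a small neighborhood of $1$. For large $t$ this is a change of coordinates, and it alters the components of the metric by a symbol of size $t^{-1}\log t$. Let $\tilde u=t-\tilde r$. Since $m^{-1}(du,dt)=-1$ and $m^{-1}(du,d\mu)=0$, the term $\mu/t$ cancels in $g^{-1}(d\tilde u,d\tilde u)$. What remains is $O(t^{-2+\eta}\langle\tilde u\rangle)$, and the same bound holds after applying the fields $\Gamma$. This is the last condition in $\mathcal A1$.
\end{proof}

\end{document}
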